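\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gs}{\mathcal{G}_{\mathrm{sep}}}
\newcommand{\Gc}{\mathcal{G}_{\mathrm{cl}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\zn}{z^{\mathrm{near}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\title[Oldroyd-B and bead--spring models from spheres in Stokes flow]{Derivation of the Oldroyd-B and bead--spring models from rigid spheres in Stokes flow}
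\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ polymer molecules, each made of $n$ rigid Brownian spheres of radius $R$ linked by springs, which sediment in a Stokes flow. The spheres interact through the exact no-slip boundary value problem, rotation and lubrication included. For independent initial data and $N^{-1}\ll R\le N^{-5/6-\varepsilon}$, we prove propagation of chaos, with a rate, towards the classical Stokes--Fokker--Planck model of polymer solutions, as long as this model has a smooth solution. The limit has an elastic stress of order one and no centre-of-mass diffusion. For Hookean dumbbells it gives the Oldroyd-B system. No separation of the spheres is assumed or propagated. The proof combines a truncated relative entropy with a Hardy inequality that remains valid up to contact.
\end{abstract}

\maketitle

\section{Introduction}
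We consider $N$ molecules suspended in a viscous fluid. Each of them consists of $n\ge2$ rigid beads, with $n$ fixed. The beads are the balls $B_a=B(X_a,R)$, where $a=(i,\alpha)$, $1\le i\le N$, $1\le\alpha\le n$. The set of configurations is
$$
\X:=\{X\in(\R^3)^{nN}:\ d_{\min}>2R\},\qquad d_{\min}:=\min_{a\ne b}d_{ab},\qquad d_{ab}:=|X_a-X_b|.
$$
Given $X\in\X$, a stirring force $h(t,x)$ and a force $\xi_a$ on each bead, the fluid velocity solves
\begin{equation}\label{stokes}
\left\{\begin{array}{rcll}
-\Delta u^N+\nabla p^N&=&h,\quad \div u^N=0,&\text{on }\R^3\setminus\bigcup_a\overline{B_a},\\
u^N&=&V_a+\Omega_a\times(x-X_a),&\text{on }\overline{B_a},
\end{array}\right.
\end{equation}
and vanishes at infinity. Inertia is neglected, so that the unknowns $(V_a,\Omega_a)$ are fixed by
\begin{equation}\label{balance}
\int_{\partial B_a}\Sigma\mathbf n+\int_{B_a}h+\xi_a=0,\qquad
\int_{\partial B_a}(x-X_a)\times\Sigma\mathbf n+\int_{B_a}(x-X_a)\times h=0.
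\end{equation}
Here $\Sigma=\nabla u^N+(\nabla u^N)^\top-p^N\mathbb I$ and $\mathbf n$ is the outer normal to $B_a$. By linearity, $V=M(X)\xi+V^h(t,X)$, where $M(X)$ is the mobility matrix of the $nN$ spheres.

We describe the molecule $i$ by its centre $x_i\in\R^3$ and its conformation $q_i$:
\begin{equation}\label{coord}
X_{(i,\alpha)}=x_i+\ell q_{i,\alpha},\qquad q_i\in\mathcal C:=\Big\{q\in(\R^3)^n:\sum_\alpha q_\alpha=0\Big\},\qquad \ell:=(6\pi NR)^{-1/2}.
\end{equation}
The beads are subject to gravity, to springs with potential $U:\mathcal C\to\R$, and to thermal agitation. The probability density $F^N(t,X)$ of the configuration then obeys the Smoluchowski equation
\begin{equation}\label{smolu}
\left\{\begin{array}{l}
\displaystyle \partial_tF^N+\sum_a\div_{X_a}(F^NV_a)=0\ \text{ on }\X,\qquad V=M\xi+V^h,\\[3mm]
\displaystyle \xi_a=\frac1N\Big(g-\nabla_{X_a}\Big[\sum_iU(q_i)+\log F^N\Big]\Big),
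\end{array}\right.
\end{equation}
with no flux through $\partial\X$. From now on $u^N=u^N(t,X;\cdot)$ is the solution of \eqref{stokes}--\eqref{balance} with these forces. Densities are taken with respect to $\prod_idx_i\,dq_i$.

\begin{remark}[About the model and the scaling]
Equation \eqref{smolu} is the standard description of Brownian particles with hydrodynamic interactions, see \cite{Batchelor,DE}. It is the Fokker--Planck equation of the diffusion whose noise has covariance $2M/N$, as the fluctuation--dissipation relation requires. The thermal energy is $1/N$ and the weight of a bead is $g/N$, so that the total elastic stress and the total weight are of order one. An isolated bead then has diffusivity $(6\pi NR)^{-1}=\ell^2$. Hence $\ell$ is the size of a molecule whose relaxation time is of order one, and the molecules are microscopic precisely when $NR\to\infty$.
\end{remark}

The kinetic theory of polymer solutions \cite{BCAH,DE,LL} replaces this system by the following equations for the density $f(t,x,q)$ of molecules:
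\begin{equation}\label{local}
\left\{\begin{array}{l}
\displaystyle \partial_tf+u\cdot\nabla_xf+\sum_\alpha(\nabla u\,q_\alpha)\cdot\nabla_\alpha f=\div_q(\nabla_qf+f\nabla U),\\[3mm]
\displaystyle -\Delta u+\nabla p=h+n\rho g+\div\sigma,\qquad\div u=0,\\[1mm]
\displaystyle \rho=\int_{\mathcal C}f\,dq,\qquad\sigma=\sum_\alpha\int_{\mathcal C}\nabla_\alpha U\otimes q_\alpha\,f\,dq .
\end{array}\right.
\end{equation}
Here $\nabla_q=(\nabla_1,\dots,\nabla_n)$ is the gradient on $\mathcal C$, and $\sigma$ is the Kramers stress. For two beads and a linear spring, \eqref{local} closes into the Oldroyd-B system \cite{Oldroyd}. The usual argument for \eqref{local} postulates that every bead obeys the Stokes drag law in a smooth ambient flow. Our aim is to prove that \eqref{local} follows from \eqref{stokes}--\eqref{smolu}.

Without springs and thermal agitation, \eqref{stokes}--\eqref{balance} is the sedimentation problem of H\"ofer \cite{Hofer} and Mecherbet \cite{Mecherbet}, who derived the transport-Stokes equation. The proof in \cite{Mecherbet} treats $R=r_0/N$. It propagates a bound on the particle concentration and a minimal distance of order at least $N^{-1/2}$, and concludes by the method of Hauray and Jabin \cite{HJ}. Einstein's viscosity correction was added in \cite{HS}, and particle inertia for monokinetic data in \cite{HMS2}.

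Less is known when the particles carry a microstructure. H\"ofer, Leocata and Mecherbet \cite{HLM} obtained the elastic stress of Brownian rigid particles, with frozen centres and with no hydrodynamic interaction in the evolution of the orientations. Duerinckx \cite{Duerinckx} derived a Doi-type model for well-separated non-Brownian particles, in which the non-Newtonian stress is a correction of the order of the small volume fraction. For polymers, convergence results for stochastic particle schemes such as \cite{JLL} take the drag law and the Kramers formula as given. A central difficulty is that the microstructure responds to the velocity gradient, so that the interaction kernel is homogeneous of degree $-3$. H\"ofer, Mecherbet and Schubert \cite{HMS1} showed on a model problem that this can rule out any mean-field description. We are not aware of an earlier derivation of \eqref{local}, or of the Oldroyd-B system, from beads that interact through the Stokes equations.

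\subsection{Main assumptions and results}
We write $\jp{y}=(1+|y|^2)^{1/2}$. The data $n,U,g,h,f^0$ do not depend on $N$, and satisfy:
\begin{itemize}
\item[(H1)] $U$ is smooth, all its derivatives of order at least two are bounded, and $U(q)\ge c|q|^2-C$ for some $c,C>0$;
\item[(H2)] $g\in\R^3$ and $h\in C_c^\infty([0,\infty)\times\R^3)$;
\item[(H3)] $f^0=\exp(-\jp x-U(q)+\varphi^0(x,q))$ is a probability density, and $\varphi^0$ is bounded together with all its derivatives.
\end{itemize}
No smallness is required. Initially, the molecules are independent with law $f^0$, conditioned not to overlap:
\begin{equation}\label{init}
F^N(0)=Z_N^{-1}\,1_\X\,(f^0)^{\otimes N}.
\end{equation}
We fix $\varepsilon\in(0,1/6)$ and assume
\begin{equation}\label{regime}
\frac1{6\pi N}\le R\le N^{-5/6-\varepsilon},\qquad\text{and we set}\quad\delta:=N^{5/6}R\le N^{-\varepsilon}.
\end{equation}
Problem \eqref{smolu}, \eqref{init} has a unique global variational solution, see Section \ref{sec_smolu}. We denote by $\mathbb P_t$ and $\mathbb E_t$ the probability and expectation under $F^N(t)$, and by $F^{N,k}$ the law of $(x_i,q_i)_{1\le i\le k}$.

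We first compare the particle system with a kinetic model that retains the size of the molecules. Nonlocal models of this type are known, see for instance \cite{BS}. Let $\Pi$ be the orthogonal projection onto $\mathcal C$. For $\ell\in[0,1]$ and a vector field $w$ we set
$$
\mathcal A_\ell[w]:=\frac1n\sum_\alpha w(x+\ell q_\alpha),\qquad
\mathcal B_\ell[w]:=\Pi\Big(\int_0^1\nabla w(x+s\ell q_\alpha)\,q_\alpha\,ds\Big)_{1\le\alpha\le n},
$$
$$
\mathcal T_\ell[w]f:=\mathcal A_\ell[w]\cdot\nabla_xf+\mathcal B_\ell[w]\cdot\nabla_qf,\qquad
\mathcal L_\ell f:=\ell^2\Big(\frac{\Delta_xf}n-g\cdot\nabla_xf\Big)+\div_q(\nabla_qf+f\nabla U).
$$
The model reads
\begin{equation}\label{nonlocal}
\left\{\begin{array}{l}
\partial_tf_\ell+\mathcal T_\ell[u_\ell]f_\ell=\mathcal L_\ell f_\ell,\qquad f_\ell(0)=f^0,\\[1mm]
-\Delta u_\ell+\nabla p_\ell=h+\rho_\ell[f_\ell]\,g+\div\sigma_\ell[f_\ell],\qquad\div u_\ell=0,
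\end{array}\right.
\end{equation}
where
$$
\rho_\ell[f]:=\sum_\alpha\int_{\mathcal C}f(x-\ell q_\alpha,q)\,dq,\qquad
\sigma_\ell[f]:=\sum_\alpha\int_0^1\!\!\int_{\mathcal C}\nabla_\alpha U\otimes q_\alpha\,f(x-s\ell q_\alpha,q)\,dq\,ds .
$$
For $\ell=0$ this is \eqref{local}. We call a solution \emph{smooth} on $[0,T]$ if $u_\ell(t)\in\dot H^1(\R^3)$ and $\jp x^2\jp q^m\nabla^k_{x,q}f_\ell\in L^\infty(0,T;L^2)$ for all $k,m$. A unique smooth solution exists on a time interval independent of $\ell\in[0,1]$, see Proposition \ref{prop_pde}.

\begin{theorem}\label{thm1}
Let $T,\Lambda>0$. There exist $C$ and $N^*$, depending only on $T,\Lambda,\varepsilon$ and the data, with the following property. Assume $N\ge N^*$ and \eqref{regime}. Let $(f_\ell,u_\ell)$ be a smooth solution of \eqref{nonlocal} on $[0,T]$, with $\ell$ as in \eqref{coord}, such that $\sup_t\|u_\ell(t)\|_{W^{2,\infty}}\le\Lambda$. Then, for all $t\in[0,T]$, all $k\le N$ and all measurable $\psi$ with $|\psi(x,q)|\le\jp q^2$,
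\begin{gather}
\|F^{N,k}(t)-f_\ell(t)^{\otimes k}\|_{L^1}\le C\sqrt k\,\delta,\label{res1}\\
\mathbb P_t\Big(\Big|\frac1N\sum_i\psi(x_i,q_i)-\int\psi f_\ell(t)\Big|>CN^{-1/4}\Big)\le C\delta,\label{res2}\\
\int_0^T\mathbb E_t\Big[\min\big(1,\|u^N-u_\ell\|^2_{L^2+L^6}\big)\Big]dt\le C\delta.\label{res3}
\end{gather}
\end{theorem}

The constants do not depend on $\ell$. This allows us to let the size of the molecules tend to zero, which gives our main result.

\begin{theorem}\label{thm2}
Let $(f,u)$ be a smooth solution of \eqref{local} with $f(0)=f^0$, on an arbitrary interval $[0,T]$. Assume \eqref{regime} and $NR\to\infty$. There exists $C$ such that, for $N$ large enough and for $t,k,\psi$ as above,
\begin{gather*}
\|F^{N,k}(t)-f(t)^{\otimes k}\|_{L^1}\le Ck\big((NR)^{-1/2}+N^{5/6}R\big),\\
\mathbb P_t\Big(\Big|\frac1N\sum_i\psi(x_i,q_i)-\int\psi f(t)\Big|>C(NR)^{-1/2}\Big)\le CN^{5/6}R,\\
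\int_0^T\mathbb E_t\Big[\min\big(1,\|u^N-u\|^2_{L^2+L^6}\big)\Big]dt\le C\big((NR)^{-1}+N^{5/6}R\big).
\end{gather*}
\end{theorem}

\begin{corollary}[Oldroyd-B]\label{cor}
In Theorem \ref{thm2}, take $n=2$, write $q=(r,-r)/\sqrt2$ with $r\in\R^3$, and let $U=|r|^2/(4\tau)$ with $\tau>0$. For each $t\le T$, the measures
$$
\rho^N:=\frac1N\sum_i\delta_{x_i},\qquad S^N:=\frac1N\sum_i\Big(\frac{r_i\otimes r_i}{2\tau}-\mathbb I\Big)\delta_{x_i}
$$
converge weakly, in probability, to $\rho(t)$ and $S(t):=\sigma(t)-\rho(t)\mathbb I$. Together with the limit $u$ of $u^N$, these fields solve
\begin{equation}\label{oldroyd}
\left\{\begin{array}{l}
-\Delta u+\nabla p=h+2\rho g+\div S,\qquad\div u=0,\qquad\partial_t\rho+u\cdot\nabla\rho=0,\\[1mm]
S+\tau\big(\partial_tS+u\cdot\nabla S-\nabla u\,S-S\,\nabla u^\top\big)=\tau\rho\,(\nabla u+\nabla u^\top).
\end{array}\right.
\end{equation}
\end{corollary}

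The proof of Theorem \ref{thm1} follows the relative entropy method of Yau \cite{Yau}, in the form used for singular mean-field limits by Jabin and Wang \cite{JW}. Two new ingredients are needed.

First, the stress fluctuations enter through their $L^2$ norm, which is very sensitive to a concentration of molecules. We therefore truncate the entropy where the ratio $F^N/f_\ell^{\otimes N}$ exceeds $e^{\sqrt N}$. At this level the fluctuations are still Gaussian, with a variance that is bounded uniformly in $\ell$ in each direction of the energy space.

Second, near contacts have to be controlled by the entropy dissipation. This dissipation degenerates at contact, and a bead may be caged by its neighbours. We observe that, among the beads which have a close neighbour, the highest one is always free to move upwards. A Hardy inequality for this single bead bounds the probability that any near contact is present.

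\subsection{Discussion of the regime}
The condition $NR\to\infty$ in Theorem \ref{thm2} means that $\ell\to0$. In the scaling $R=r_0/N$ of \cite{Mecherbet}, with $r_0\ge1/(6\pi)$, Theorem \ref{thm1} gives the nonlocal limit \eqref{nonlocal} instead. In both cases the volume fraction of the beads vanishes while $N\ell^3\to\infty$. The molecules thus overlap, and the singularity of their interaction is softened at a distance much larger than $N^{-1/3}$. This is why there is no conflict with \cite{HMS1}.

Unlike in \cite{Hofer,Mecherbet}, one cannot expect the beads to stay apart. The classical formula for the encounter rate of Brownian spheres predicts about $N^2\ell^2R\sim N$ approaches to a distance of order $R$ per unit time. We only show that there is none at most times.

The exponent $5/6$ comes from the proof, and we do not expect it to be optimal. Assumption (H1) covers Rouse chains and nonlinear springs of bounded stiffness, but not the singular FENE potential. Fluid inertia is not considered.

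\subsection{Outline of the paper and main notations}
Section 2 collects what we need on the Stokes problem and defines $F^N$. Section 3 studies the limiting equations. In Section 4 we control the concentration of the beads and their distances. Section 5 compares the exact velocities with the mean-field ones. The main results are proved in Section 6. The appendix contains the Hardy inequality and the statement of a concentration inequality.

\begin{notation}
The space $\dot H^1_\sigma$ consists of the divergence-free fields in $L^6(\R^3)$ whose gradient is in $L^2$. It is endowed with $\langle u,w\rangle=\int\nabla u:\nabla w$, and $\|\cdot\|$ without index is the associated norm. We use $(\nabla u)_{jk}=\partial_ku_j$ and $(\div\sigma)_j=\sum_k\partial_k\sigma_{jk}$. The constants $c,C>0$, and those implicit in $\lesssim$ and $\simeq$, may depend on $T,\Lambda,\varepsilon$ and the data, but never on $N$, $R$, $\ell$ or $X$. The number $N$ is always assumed large enough.
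\end{notation}

\section{Reminder on the Stokes problem}
\subsection{Particular solutions and variational formulation}
Let
$$\Phi(x)=\frac1{8\pi}\Big(\frac{\mathbb I}{|x|}+\frac{x\otimes x}{|x|^3}\Big)$$
be the Oseen tensor and $u^h:=\Phi*h$. Since $\Phi$ is biharmonic away from the origin, its mean over $\partial B(x,r)$ is $\Phi(x)+\frac{r^2}6\Delta\Phi(x)$ for $r<|x|$. Let $\Phi_R(x)$ be the mean of $\Phi$ over $\partial B(x,R)$. This is the flow of a translating sphere: $\Phi_R=(6\pi R)^{-1}\mathbb I$ on $B(0,R)$, and $\|\Phi_R\xi\|^2=|\xi|^2/(6\pi R)$ for $\xi\in\R^3$.

Let $\mathcal V_X\subset\dot H^1_\sigma$ be the subspace of the fields that are rigid on every $B_a$, and let $P_X$ be the orthogonal projection onto it. The weak form of \eqref{stokes}--\eqref{balance} is
$$
u^N\in\mathcal V_X,\qquad\langle u^N,w\rangle=\sum_a\xi_a\cdot w(X_a)+\int h\cdot w\quad\text{for all }w\in\mathcal V_X .
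$$
Since $\langle\Phi_R(\cdot-X_a)\xi_a,w\rangle=\xi_a\cdot w(X_a)$ for such $w$, we have, in the spirit of \cite{Luke},
\begin{equation}\label{proj}
u^N=P_Xz[\xi],\qquad z[\xi]:=u^h+\sum_a\Phi_R(\cdot-X_a)\xi_a .
\end{equation}
In particular $M$ is symmetric, it is bounded on $\X$ for fixed $N$, and
$$
|\xi|_M^2:=\xi\cdot M\xi=\|P_X(z[\xi]-u^h)\|^2 .
$$
Let $|V|_*:=\sup\{\xi\cdot V:|\xi|_M\le1\}$ be the dual norm. The Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
|(w(X_a))_a|_*\le\|w\|\quad\text{for all }w\in\mathcal V_X .
\end{equation}

We split $\Phi_R$ at the scale $\lambda:=N^{-1/3}$. Combining two fixed profiles rescaled by $\lambda$, we find a smooth radial function $\eta$, not necessarily positive, supported in $B(0,\lambda)$ and such that $\int\eta=1$, $\int|x|^2\eta=R^2$ and $|\eta|\lesssim\lambda^{-3}$. We set
$$
\Phi^\lambda:=\eta*\Phi,\qquad\Psi:=\Phi_R-\Phi^\lambda .
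$$
By the mean value formula above, $\Psi$ vanishes outside $B(0,\lambda)$. Moreover, for $\xi\in\R^3$,
\begin{equation}\label{kernels}
|\Phi^\lambda|+\lambda|\nabla\Phi^\lambda|\lesssim\frac1\lambda,\quad
|\Psi|+|x||\nabla\Psi|\lesssim\frac1{|x|},\quad
\|\Phi^\lambda\xi\|^2\lesssim\frac{|\xi|^2}\lambda,\quad\|\Psi\xi\|^2\lesssim\frac{|\xi|^2}R .
\end{equation}

Finally, a divergence-free Lipschitz field $\varphi$ on $B_a$ has a divergence-free extension $E_a\varphi\in H^1_0(B(X_a,2R))$ such that
\begin{equation}\label{ext}
\|E_a\varphi\|^2\lesssim R\big(\|\varphi\|_{L^\infty(B_a)}+R\|\nabla\varphi\|_{L^\infty(B_a)}\big)^2 .
\end{equation}
As in \cite{Mecherbet}, it is obtained by truncating a Lipschitz extension and applying the Bogovskii operator on the annulus, see \cite[Theorem III.3.1]{Galdi}.

\subsection{A lower bound for the mobility}
We measure the gap around the bead $a$ by
$$\omega_a:=\min\big(1,\ \min_{b\ne a}d_{ab}/R-2\big).$$
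The next bound holds for all configurations. Its proof uses test fields of the kind that is classical in lubrication theory, see for instance \cite{HT}.

\begin{lemma}\label{lem_mob}
For all $X\in\X$ and all $\xi$, we have $\sum_a\omega_a|\xi_a|^2\lesssim R\,|\xi|_M^2$.
\end{lemma}
\begin{proof}
Given $V_a\in\R^3$, we construct a divergence-free field $w_a$ supported in $\overline{B(X_a,2R)}$, equal to $V_a$ on $B_a$ and to $0$ on the other beads, with $\|w_a\|^2\lesssim R|V_a|^2/\omega_a$. This suffices. Indeed the supports have bounded overlap, so that \eqref{dual} with $V_a=\omega_a\xi_a$ gives
$$\sum_a\omega_a|\xi_a|^2\le|\xi|_M\Big\|\sum_aw_a\Big\|\lesssim|\xi|_M\Big(R\sum_a\omega_a|\xi_a|^2\Big)^{1/2}.$$

By scaling, let $R=1$ and $X_a=0$. Only the beads $b\ne a$ with $|X_b|<3$ matter, and their number is bounded. For two of them, the directions $\theta_b:=X_b/|X_b|$ satisfy $4<d_{bb'}^2\le1+9|\theta_b-\theta_{b'}|^2$, hence $|\theta_b-\theta_{b'}|>1/2$. Let $\chi_1\in C_c^\infty(B(0,1/4))$ be equal to $1$ near $0$, and
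$$
Y(x):=\frac12V_a\times x-\frac12\sum_b\nabla\big[\chi_1(x-\theta_b)\,(V_a\times\theta_b)\cdot x\big].
$$
Then $\curl Y=V_a$, $Y(\theta_b)=0$ and $\|Y\|_{C^2(B(0,2))}\lesssim|V_a|$. Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We set
$$
s_b(x):=|x|+|x-X_b|-2\ge\omega_a,\qquad
\chi:=\chi_0(|x|-1)\prod_b\chi_0\Big(\frac{|x|-1}{s_b(x)}\Big),\qquad w_a:=\curl(\chi Y).
$$
We have $\chi=1$ on $B_a$. On $B_b$ we have $s_b\le|x|-1$, so that $\chi=0$.

Let $x\in B(0,2)$ lie outside the beads. Then $s_b\ge|x|-1$ and $s_b\ge|x|-x\cdot\theta_b$, hence
$$|x-\theta_b|^2=(|x|-1)^2+2(|x|-x\cdot\theta_b)\le3s_b.$$
With $s:=\min(1,\min_bs_b)$, we deduce $|Y|\lesssim|V_a|\sqrt s$. We also deduce that the set of such $x$ with $s\le t$ has measure $O(t^2)$. Since $|\nabla^j\chi|\lesssim s^{-j}$ for $j\le2$, we obtain $\|w_a\|^2\lesssim|V_a|^2\int s^{-3}\lesssim|V_a|^2/\omega_a$.
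\end{proof}

\subsection{The Smoluchowski equation}\label{sec_smolu}
Let $\gamma:=\exp(-\sum_i(\jp{x_i}+U(q_i)))$ and write $F^N=\gamma\phi$. The flux in \eqref{smolu} is
$$
J:=F^NV=\gamma\Big(\phi W-\frac1NM\nabla\phi\Big),\qquad W:=V^h+\frac1NM\Big(g+\nabla_{X_a}\sum_i\jp{x_i}\Big)_a,
$$
and $|W|_*$ is bounded for fixed $N$. By Lemma \ref{lem_mob},
$$\mathbb V:=\Big\{\phi\in H^1_{\rm loc}(\X):\int_\X(\phi^2+|\nabla\phi|_M^2)\gamma<\infty\Big\}$$
is a Hilbert space, which is dense in $L^2(\gamma)$. We understand \eqref{smolu} and the no-flux condition in the usual variational sense:
$$
\phi\in L^2(0,T;\mathbb V)\cap C([0,T];L^2(\gamma)),\qquad\frac d{dt}\int_\X F^N\psi=\int_\X J\cdot\nabla\psi\quad\text{for all }\psi\in\mathbb V .
$$
The bilinear form is bounded and satisfies G\aa rding's inequality, and $\phi(0)$ is bounded. Lions' theorem \cite[Theorem 10.9]{Brezis} thus gives a unique solution for every $T$. Testing with $\phi_-$ and with $1$ shows that $F^N(t)$ is a probability density. By uniqueness, it is symmetric under permutations of the molecules. Note also that $J\in L^1((0,T)\times\X)$.

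\section{Analysis of the limiting equations}
If $\ell>0$, the gradient with respect to the position $x+\ell q_\alpha$ of one bead is $\frac1n\nabla_x+\frac1\ell\nabla_\alpha$. Moreover $(\mathcal A_\ell[w],\mathcal B_\ell[w])$ is the vector field $(w(x+\ell q_\alpha))_\alpha$ written in the coordinates $(x,q)$:
\begin{equation}\label{transport}
\mathcal T_\ell[w]=\sum_\alpha w(x+\ell q_\alpha)\cdot\Big(\frac1n\nabla_x+\frac1\ell\nabla_\alpha\Big).
\end{equation}
Hence $(\mathcal A_\ell[w],\mathcal B_\ell[w])$ is divergence free when $w$ is, and the same holds for $\ell=0$. We write $D:=(\ell\nabla_x,\nabla_q)$.

\subsection{Existence and the limit of small molecules}
Local existence for systems such as \eqref{local} is classical \cite{Renardy}, but we need estimates that are uniform in $\ell$. We set
$$
\|f\|_{s,m}^2:=\sum_{j+k\le s}\big\|\jp x^2\jp q^{m-j}\nabla_x^jD^kf\big\|_{L^2}^2,\qquad
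\mathcal S_\ell f:=\Phi*\big(\rho_\ell[f]g+\div\sigma_\ell[f]\big).
$$
We always take $m\ge s+3n$. Minkowski's inequality in $q$ bounds the norms of $\rho_\ell[f]$ in $L^{6/5}\cap H^s$ and of $\sigma_\ell[f]$ in $H^s$, whence
\begin{equation}\label{S_est}
\|\nabla\mathcal S_\ell f\|_{H^s}\lesssim\|f\|_{s,m}.
\end{equation}

\begin{lemma}\label{lem_energy}
Let $s\ge4$ and $w\in\dot H^1_\sigma$. Uniformly in $\ell\in[0,1]$,
\begin{equation}\label{T_est}
\|\mathcal T_\ell[w]f\|_{s,m}\lesssim\|\nabla w\|_{H^s}\|f\|_{s+1,m+1}.
\end{equation}
If $\partial_tf+\mathcal T_\ell[w]f-\mathcal L_\ell f=f_1$, then
\begin{equation}\label{E_est}
\frac d{dt}\|f\|_{s,m}\lesssim(1+\|\nabla w\|_{H^{s-1}})\|f\|_{s,m}+\|\nabla w\|_{H^s}\|f\|_{s-1,m}+\|f_1\|_{s,m}.
\end{equation}
\end{lemma}
\begin{proof}
We first estimate the commutator of $\nabla_x^jD^k$ with $\mathcal T_\ell[w]$. Suppose that $\nabla_x^{j'}D^{k'}$ falls on the coefficients, with $r:=j'+k'\ge1$. Up to translations of $w$ and averages of them, we get terms of the form
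$$
\nabla^rw\;\nabla_x^{j-r+1}D^kf\quad\text{and}\quad q\,\nabla^{r+1}w\;\nabla_x^{j-r}D^{k+1}f\qquad\text{if }k'=0,
$$
and, by \eqref{transport} (or directly if $\ell=0$),
$$
\ell^{k'-1}\nabla^rw\;\nabla_x^{j-j'}D^{k-k'+1}f\qquad\text{if }k'\ge1.
$$
For fixed $q$ we use the product rule $H^{s-1-r}\cdot H^{r-1}\subset L^2(\R^3)$ if $r<s$, and $L^2\cdot H^2\subset L^2(\R^3)$ if $r=s$. This puts at most $r-1$ further derivatives $\nabla_x$ on $f$. The total order on $f$ is then at most $s$, and at most $3$ if $r=s$.

It remains to check the weights. In the first term, $f$ carries at most $j$ derivatives $\nabla_x$. In the second it carries at most $j-1$, so that the weight absorbs the factor $q$. In the third, $\ell^{k'-1}$ turns $k'-1$ of the additional derivatives into $D$, and at most $j$ remain. The commutator is therefore bounded, in $L^2$ with weight $\jp x^2\jp q^{m-j}$, by the first two terms on the right-hand side of \eqref{E_est}.

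Estimate \eqref{T_est} follows, since $|\mathcal A_\ell[w]|+|\mathcal B_\ell[w]|/\jp q\lesssim\|\nabla w\|_{H^2}$. For \eqref{E_est}, we perform the weighted $L^2$ estimate for $\nabla_x^jD^kf$. The transport field is divergence free, its action on the weights is controlled by the last bound, and the diffusion has a good sign. The drift $\nabla U$ grows at most linearly, and its commutator with $D^k$ has bounded coefficients by (H1).
\end{proof}

\begin{proposition}\label{prop_pde}
There exists $T_0>0$ such that \eqref{nonlocal} has a unique smooth solution on $[0,T_0]$ for all $\ell\in[0,1]$. If \eqref{local} has a smooth solution $(f,u)$ on some interval $[0,T]$, then so does \eqref{nonlocal} for $\ell$ small enough, and
\begin{equation}\label{ell_limit}
\sup_{t\le T}\Big(\int\jp q^2|f_\ell-f|\,dx\,dq+\|\nabla(u_\ell-u)\|_{H^4}\Big)\le C\ell .
\end{equation}
\end{proposition}
\begin{proof}
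Let $m_0:=4+3n$. We iterate the map that sends $f$ to the solution of the linear equation with $w=u^h+\mathcal S_\ell f$. By \eqref{S_est}--\eqref{E_est}, on a short interval independent of $\ell$, the iterates are bounded for $\|\cdot\|_{5,m_0+1}$ and contract for $\|\cdot\|_{4,m_0}$. This gives existence and uniqueness. As long as $\|f_\ell\|_{4,m_0}$ is bounded, \eqref{E_est} is linear in the highest norm. By induction on $s$ all the norms remain bounded, so the solution is smooth and can be continued.

The difference $\phi:=f_\ell-f$ satisfies $u_\ell-u=\mathcal S_\ell\phi+(\mathcal S_\ell-\mathcal S_0)f$ and
$$
\partial_t\phi+\mathcal T_\ell[u_\ell]\phi-\mathcal L_\ell\phi=-\mathcal T_\ell[u_\ell-u]f-(\mathcal T_\ell[u]-\mathcal T_0[u])f+(\mathcal L_\ell-\mathcal L_0)f .
$$
Since $(f,u)$ is smooth, differentiation in $\ell$ shows that the last two terms are $O(\ell)$ for $\|\cdot\|_{4,m_0}$, and that $\|\nabla(\mathcal S_\ell-\mathcal S_0)f\|_{H^4}=O(\ell)$. Hence $y:=\|\phi\|_{4,m_0}$ obeys $\dot y\le C(\ell+y+y^2)$ and $y(0)=0$. For small $\ell$ we get $y\le C\ell$ on $[0,T]$, which implies \eqref{ell_limit}.
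\end{proof}

\subsection{Pointwise bounds}
From here to the end of Section \ref{sec_proof1}, we make the assumptions of Theorem \ref{thm1}. We drop the index $\ell$ and write $(f,u)$ for $(f_\ell,u_\ell)$.

\begin{proposition}\label{prop_point}
On $[0,T]$ we have $\|\nabla u\|_{H^1}\lesssim1$ and
$$
0<f\lesssim e^{-\jp x-c|q|^2},\qquad|Df|\lesssim\jp qf,\qquad|\nabla_xf|+|\partial_tf|\lesssim\jp q^2f .
$$
\end{proposition}
\begin{proof}
Fix $t$. Let $(\hat x,\hat q)$ start from $(x,q)$ and solve
$$
d\hat x=-(\mathcal A[u(t-s)]+\ell^2g)\,ds+\ell\sqrt{2/n}\,dW^1,\qquad d\hat q=(\nabla U-\mathcal B[u(t-s)])\,ds+\sqrt2\,dW^2,
$$
where $(W^1,W^2)$ is a standard Brownian motion. The Feynman--Kac formula gives
$$
f(t,x,q)=\mathbb E\,e^\Theta,\qquad\Theta:=\log f^0(\hat x(t),\hat q(t))+\int_0^t\Delta U(\hat q(s))\,ds .
$$
Set $W_*:=1+\sup_{s\le t}|(W^1,W^2)(s)|$ and $q_*:=\sup_{s\le t}\jp{\hat q(s)}$. The first drift is bounded and the second is $O(\jp{\hat q})$. Gronwall's lemma, forwards and backwards, yields
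$$
|\hat x(t)-x|\lesssim W_*,\qquad q_*\lesssim\jp q+W_*,\qquad\jp q\lesssim|\hat q(t)|+W_* .
$$
Thus $-C(\jp q^2+W_*^2)\le\Theta+\jp x\le CW_*-c_1|\hat q(t)|^2$ for every small enough $c_1>0$. Since $W_*$ has Gaussian tails, a small choice of $c_1$ gives
$$e^{-\jp x-C|q|^2}\lesssim f\lesssim e^{-\jp x-c|q|^2}.$$
Let $\mathbb E'$ be the expectation with density $e^\Theta/f$. The same bounds show that $\mathbb E'e^{cW_*^2}\le e^{C\jp q^2}$ for small $c$. By Jensen's inequality, $\mathbb E'q_*^2\lesssim\jp q^2$.

In the variables $(x/\ell,q)$, the gradient is $D$. By \eqref{transport}, the drift has bounded first and second derivatives in these variables. The noise is additive, so the flow has the same property. Hence $|D\Theta|+|D^2\Theta|\lesssim q_*$ and $|\nabla_x\hat x|\lesssim1$. Since $|\nabla_x\mathcal B[u]|\lesssim|q|$ and $|\nabla_q\mathcal B[u]|\lesssim1$, we next get $|\nabla_x\hat q|\lesssim q_*$, and so $|\nabla_x\Theta|\lesssim q_*^2$. Differentiating under the expectation, we obtain
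$$|Df|\lesssim\jp qf,\qquad|D^2f|+|\nabla_xf|\lesssim\jp q^2f.$$
The bound on $\partial_tf$ follows from the equation, and the bound on $u$ from \eqref{S_est} with $s=1$.
\end{proof}

\section{Control of the particle concentration and distance}
The time $t\in[0,T]$ is fixed in Sections 4 and 5. We recall that $\lambda=N^{-1/3}$ and set
$$K:=N^{1/2},\qquad L:=\log N.$$
By \eqref{regime}, $\delta\gtrsim N^{-1/6}$ and $\delta^{1/2}L^3\le1$. We will use the relations
\begin{equation}\label{scales}
\frac R\lambda=\frac\delta K,\qquad\frac{\lambda\sqrt K}\ell\simeq\delta^{1/2},\qquad\frac{\ell\sqrt K}R\simeq\frac N{\delta^{3/2}},\qquad N^2R^3=\frac{\delta^3}K,\qquad N^2R^2\lambda=\delta^2 .
\end{equation}
Let $\bar F:=f^{\otimes N}$. It is a probability density on the whole space $(\R^3)^{nN}$, and we write $\bar{\mathbb P}$, $\bar{\mathbb E}$ for the associated probability and expectation. The mean-field forces and velocities are
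$$
\bar\xi_a:=\frac1N\Big(g-\nabla_{X_a}\Big[\sum_iU(q_i)+\log\bar F\Big]\Big),\qquad v_a:=u(X_a)+\frac{\bar\xi_a}{6\pi R}.
$$
They depend only on the molecule that contains $a$. As $(6\pi R)^{-1}=N\ell^2$, the kinetic equation in \eqref{nonlocal} says that
\begin{equation}\label{liouville}
\partial_t\bar F+\sum_a\div_{X_a}(\bar Fv_a)=0 .
\end{equation}
Let $m_a:=\jp{q_i}$ for $a=(i,\alpha)$. Proposition \ref{prop_point} gives
\begin{equation}\label{bounds}
|\nabla_{X_a}\log\bar F|\lesssim\frac{m_a}\ell,\quad|\bar\xi_a|^2\lesssim\frac RNm_a^2,\quad|v_a-u(X_a)|\lesssim\ell m_a,\quad|\partial_t\log\bar F|\lesssim\sum_am_a^2 .
\end{equation}
Finally, we decompose the field $z[\bar\xi]$ of \eqref{proj} as
\begin{equation}\label{decomp}
z[\bar\xi]=u+\zn+e,\qquad\zn:=\sum_a\Psi(\cdot-X_a)\bar\xi_a,\qquad e:=u^h-u+\sum_ie_i,
\end{equation}
where $e_i:=\sum_{a=(i,\alpha)}\Phi^\lambda(\cdot-X_a)\bar\xi_a$ is the far field of the molecule $i$.

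\subsection{Typical configurations}
\begin{lemma}[Control of the far field]\label{lem_far}
Let $s_*:=L^{-1}\sqrt{K/\delta}$. There exists $C_1$ such that
$$\bar{\mathbb P}\big(\sqrt N\|e\|\ge C_1\sqrt{\delta K}+s\big)\le4e^{-cs^2}\quad\text{for }0\le s\le s_* .$$
\end{lemma}
\begin{proof}
Let $w\in\dot H^1_\sigma$ and $\tilde w:=\eta*w$, so that $\|\tilde w\|\lesssim\|w\|$. By \eqref{transport},
$$
N\langle e_i,w\rangle=\big[(ng-\nabla_x\log f)\cdot\mathcal A[\tilde w]-\nabla_q(U+\log f)\cdot\mathcal B[\tilde w]\big](x_i,q_i).
$$
The terms containing $\log f$ have total mean zero, because $(\mathcal A[\tilde w],\mathcal B[\tilde w])$ is divergence free. By the Stokes equation in \eqref{nonlocal}, the other terms have mean $\langle u-u^h,\tilde w\rangle$. Hence $\bar{\mathbb E}e=\eta*(u-u^h)-(u-u^h)$, and
$$N\|\bar{\mathbb E}e\|^2\lesssim N\lambda^2\|\nabla^2(u-u^h)\|_{L^2}^2\lesssim\delta K.$$

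The variables $Y_i:=\sqrt N(e_i-\bar{\mathbb E}e_i)$ are independent and centred. For fixed $q$ we have $\|\mathcal A[\tilde w]\|_{L^6_x}\lesssim\|w\|$ and $\|\mathcal B[\tilde w]\|_{L^2_x}\lesssim|q|\,\|w\|$. Proposition \ref{prop_point} thus gives, uniformly in $\ell$,
$$
\sum_i\bar{\mathbb E}\langle Y_i,w\rangle^2\lesssim\int e^{-\jp x-c|q|^2}\jp q^4\big(|\mathcal A[\tilde w]|^2+|\mathcal B[\tilde w]|^2\big)\,dx\,dq\lesssim\|w\|^2 .
$$
On the other hand, \eqref{kernels}, \eqref{bounds} and \eqref{scales} yield $\|Y_i\|^2\lesssim\jp{q_i}^2\delta/K$. Therefore
$$\bar{\mathbb E}\Big\|\sum_iY_i\Big\|^2\lesssim\delta K,\qquad\big\|\max_i\|Y_i\|\big\|_{\psi_1}\lesssim L\sqrt{\delta/K}=\frac1{s_*}.$$
Theorem \ref{thm_ada} bounds the probability in the statement by $e^{-cs^2}+3e^{-css_*}$.
\end{proof}

We tile $\R^3$ with cubes $Q$ of side $\lambda$ parallel to the axes, and denote by $n_Q$ the number of centres $X_a$ in $Q$.

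\begin{lemma}[Control of the concentration]\label{lem_conc}
There exists $C_0$ such that
$$\mathcal N:=\sum_Q(n_Q-C_0L)_++\sum_a(m_a^2-C_0L)_+\quad\text{satisfies}\quad\bar{\mathbb P}(\mathcal N>C_0K)\le e^{-5K}.$$
\end{lemma}
\begin{proof}
It suffices to show that $\bar{\mathbb E}e^{c\mathcal N}\le C$ for all large $C_0$, with $c,C$ independent of $C_0$. By H\"older's inequality, we may treat each of the two sums and each value of $\alpha$ separately. For the second sum, we use independence and
$$\bar{\mathbb E}\exp\big(c(m_a^2-C_0L)_+\big)\le1+Ce^{-cC_0L}\le1+C/N.$$
For the first sum, the points $(X_{(i,\alpha)})_{i}$ are independent with a common bounded density. Let $n_Q^\alpha$ count those in $Q$. The quantity $\sum_Q(n^\alpha_Q-L)_+$ increases with the number of points. Up to a constant factor, we may therefore replace $N$ by a Poisson variable of mean $N$. The $n^\alpha_Q$ are then independent Poisson variables whose means $\kappa_Q\lesssim N\lambda^3=1$ add up to $N$. We conclude by taking the product over $Q$ of
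$$\mathbb E\exp\big((n^\alpha_Q-L)_+\big)\le1+N^{-1}\,\mathbb E\big[e^{n^\alpha_Q}1_{n^\alpha_Q\ge1}\big]\le1+C\kappa_Q/N.$$
\end{proof}

\begin{definition}[Typical configurations]
We set
$$\G:=\big\{X\in\X:\ \mathcal N\le C_0K,\ \sqrt N\|e\|\le C_1\sqrt{\delta K}+s_*\big\},$$
and we split this set into $\Gs:=\G\cap\{d_{\min}\ge20R\}$ and $\Gc:=\G\cap\{d_{\min}<20R\}$.
\end{definition}

Since $s_*^2/K\to\infty$, the two lemmas give $\bar{\mathbb P}(\X\setminus\G)\le e^{-4K}$. Let $\nu_a$ be the number of centres within distance $10\lambda$ of $X_a$, including $X_a$. On $\G$ we have
\begin{equation}\label{typical}
\|e\|\lesssim1,\qquad\nu_a+m_a^2\lesssim K,\qquad\sum_{b:\,d_{ab}\le2\lambda}m_b^2\lesssim KL,\qquad\sum_a\nu_am_a^2\lesssim NL^2 .
\end{equation}
The first three bounds follow directly from the definition. For the last one, we note that $\sum_a\nu_a\lesssim\sum_Qn_Q^2\lesssim NL+K^2$ and that $\sum_a\nu_am_a^2\le C_0L\sum_a\nu_a+C_0K\max_a\nu_a$.

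\subsection{Control of the distances by the dissipation}
We call $\Gamma\in H^1_{\rm loc}(\X)$ \emph{admissible} if $e^{-K}\le\Gamma\le e^K$ and $\int_\X\Gamma\bar F\le2$. To such a function we associate
$$
d\mu:=\Gamma\bar F\,1_\X\prod_idx_i\,dq_i,\qquad\D:=\frac1N\int|\nabla\log\Gamma|_M^2\,d\mu .
$$
Atypical configurations are negligible for $\mu$. Indeed, by the Cauchy--Schwarz inequality,
\begin{equation}\label{atypical}
\int_{\X\setminus\G}N^2\sum_am_a^2\,d\mu\lesssim e^KN^3\,\bar{\mathbb P}(\X\setminus\G)^{1/2}\le1 .
\end{equation}

\begin{proposition}[Control of the distances]\label{prop_dist}
For every admissible $\Gamma$,
\begin{align}
N\mu(\Gc)&\lesssim\delta^3L^2(\D+K),\label{close}\\
R^2K\int_{\Gs}\sum_{a\ne b}\frac{1_{d_{ab}\le2\lambda}}{d_{ab}^2}\,d\mu&\lesssim\delta^2L^2(\D+K).\label{pairs}
\end{align}
\end{proposition}
\begin{proof}
We say that the bead $a$ is \emph{exposed} if the third coordinate of $X_a$ is at least that of $X_b$ whenever $d_{bb'}<20R$, with $a,b,b'$ distinct. We claim that, for $R\le r\le2\lambda$,
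\begin{equation}\label{hardyN}
\int_\G\ \sum_{a\text{ exposed}}\ \sum_{b\ne a}\frac{1_{d_{ab}\le r}}{d_{ab}^2}\,d\mu\lesssim KNR\,\D+rN^2L^2 .
\end{equation}
On $\Gs$ all the beads are exposed, so that \eqref{pairs} follows from the case $r=2\lambda$ and \eqref{scales}. On $\Gc$, consider the beads whose centre is at distance less than $20R$ from another centre. A highest one among them is exposed. The integrand for $r=20R$ is therefore at least $(20R)^{-2}$ on $\Gc$, and \eqref{close} follows.

To prove \eqref{hardyN}, we fix $a$ and the positions $\mathcal Y=\{X_b\}_{b\ne a}$, and we let $y=X_a$ vary. In the notation of Lemma \ref{lem_hardy}, the configuration lies in $\X$ when $y\in\mathcal F$. The bead $a$ is then exposed exactly when $y\in\mathcal O$, and $\omega(y)=\omega_a$.

Consider a cube $Q$ containing some $y$ for which the configuration is in $\G$. Let $\nu_Q$ be the number of points of $\mathcal Y$ within distance $2\lambda$ of $Q$. We have $\nu_Q\le\nu_a$ for every $y\in5Q$, and in particular $\nu_Q\lesssim K$. Since $\lambda\le\ell$, we also have $m_a\lesssim\sqrt K$ for all $y\in5Q$. By \eqref{bounds} and \eqref{scales}, the oscillation of $\log\bar F$ on $5Q$ is then bounded. We may thus insert the weight $\bar F$ in Lemma \ref{lem_hardy}. With $\psi=\sqrt\Gamma$, this gives
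$$
\int_{Q\cap\mathcal O}\sum_{b\ne a}\frac{1_{d_{ab}\le r}}{d_{ab}^2}\,\Gamma\bar F\,dy\lesssim\int_{5Q\cap\mathcal F}\Big(K\omega_a|\nabla_{X_a}\log\Gamma|^2+rN\nu_a\Big)\Gamma\bar F\,dy .
$$
We sum over $Q$, integrate over $\mathcal Y$ and sum over $a$. By Lemma \ref{lem_mob}, the first term gives at most $CKNR\,\D$. By \eqref{typical} and \eqref{atypical}, the second one gives at most $CrN^2L^2$.
\end{proof}

\section{Analysis of the stationary Stokes problem}
Let $\bar u:=P_Xz[\bar\xi]$ be the exact flow generated by the mean-field forces, and let $\bar V:=M\bar\xi+V^h=(\bar u(X_a))_a$ be the exact velocities. In this section we show that $\bar V$ is close to $v$, which justifies the Stokes drag law in the ambient flow $u$. The error is measured by
$$
\mathcal W:=1+N\|e\|^2+R^2KL\sum_{a\ne b}\frac{1_{d_{ab}\le2\lambda}}{d_{ab}^2}.
$$

\begin{proposition}\label{prop_static}
\begin{enumerate}
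\item[(i)] The quantity $|\bar V|_*^2+1_{d_{\min}\ge10R}\,|v|_*^2$ is bounded by $C\sum_am_a^2$ on $\X$, and by $CL^2$ on $\G$.
\item[(ii)] On $\Gs$ we have $N|\bar V-v|_*^2+N\|\bar u-u-\zn\|^2\lesssim\mathcal W$.
\item[(iii)] For every admissible $\Gamma$,
$$\int_{\Gs}\mathcal W\,d\mu\lesssim\int_\X(\Gamma\log\Gamma-\Gamma+1)\bar F+\delta(\D+K).$$
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By \eqref{dual}, $|\bar V|_*\le\|z[\bar\xi]\|$. On $\X$ we use
$$\|z[\bar\xi]\|^2\lesssim1+\frac NR\sum_a|\bar\xi_a|^2\lesssim\sum_am_a^2.$$
On $\G$ we use \eqref{decomp}. The support of $\Psi(\cdot-X_a)$ meets at most $\nu_a$ supports of the same type. Hence \eqref{kernels}, \eqref{bounds} and \eqref{typical} give
\begin{equation}\label{near}
\|\zn\|^2\lesssim\frac1R\sum_a\nu_a|\bar\xi_a|^2\lesssim L^2,\qquad\|\zn\|_{L^2}^2\lesssim\lambda\sum_a\nu_a|\bar\xi_a|^2\lesssim\lambda RL^2 ,
\end{equation}
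and therefore $\|z[\bar\xi]\|\lesssim L$. If $d_{\min}\ge10R$, the field $u+\sum_aE_a(v_a-u)$ equals $v_a$ on each $B_a$. By \eqref{dual} and \eqref{ext},
$$|v|_*^2\lesssim1+R\sum_a(R^2+\ell^2m_a^2)\lesssim1+\frac1N\sum_am_a^2,$$
which is $O(L^2)$ on $\G$.

(ii) On $B_a$ we have $\Phi_R(\cdot-X_a)\bar\xi_a=v_a-u(X_a)$. The mismatch $\varphi_a:=v_a-u-\zn$ on $B_a$ is thus
$$
\varphi_a(x)=u(X_a)-u(x)+\Phi^\lambda(x-X_a)\bar\xi_a-\sum_{b\ne a}\Psi(x-X_b)\bar\xi_b .
$$
By \eqref{kernels},
$$|\varphi_a|+R|\nabla\varphi_a|\lesssim R+\frac{|\bar\xi_a|}\lambda+\sum_{b\ne a}1_{d_{ab}\le2\lambda}\frac{|\bar\xi_b|}{d_{ab}}.$$
The terms of $w':=\sum_aE_a\varphi_a$ have disjoint supports. Using \eqref{ext}, \eqref{bounds} and the Cauchy--Schwarz inequality, and then \eqref{scales} and \eqref{typical}, we get
$$
N\|w'\|^2\lesssim N^2R^3+\frac{R^2}{\lambda^2}\sum_am_a^2+R^2\sum_a\Big(\sum_{b:\,d_{ab}\le2\lambda}m_b^2\Big)\sum_{b\ne a}\frac{1_{d_{ab}\le2\lambda}}{d_{ab}^2}\lesssim\mathcal W .
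$$
The field $w:=u+\zn+w'$ equals $v_a$ on each $B_a$, so it belongs to $\mathcal V_X$. Hence $\bar u-w=P_X(e-w')$, and $N\|\bar u-w\|^2\lesssim\mathcal W$. Both bounds follow, the first one by \eqref{dual}.

(iii) Let $\Xi:=1_\G\,(\sqrt N\|e\|-C_1\sqrt{\delta K})_+^2\le s_*^2$. By Lemma \ref{lem_far}, $\bar{\mathbb E}e^{c\Xi}\lesssim1$ for small $c$. Young's inequality $c\,\Xi\,\Gamma\le\Gamma\log\Gamma-\Gamma+e^{c\Xi}$ then gives
$$\int_\G N\|e\|^2\,d\mu\lesssim\delta K+\int_\X(\Gamma\log\Gamma-\Gamma+1)\bar F .$$
By \eqref{pairs}, the last term of $\mathcal W$ contributes at most $C\delta^2L^3(\D+K)\le C\delta(\D+K)$.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of Theorem \ref{thm1}}\label{sec_proof1}
For $s\ge0$, let $\hat s$ be the point of $[e^{-K},e^K]$ closest to $s$, and set
$$\beta(s):=s\log\hat s-\hat s+1.$$
This function is convex and of class $C^1$, and
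$$\beta'(s)=\log\hat s,\qquad s\beta'(s)-\beta(s)=\hat s-1,\qquad\beta(s)\ge\hat s\log\hat s-\hat s+1\ge0 .$$
On $\X$ we define $G:=F^N/\bar F$ and $\Gamma:=\hat G$. For almost every $t$ the function $\Gamma$ is admissible, and we denote by $\mu$ and $\D$ the associated measure and dissipation. The truncated entropy is
$$H(t):=\int_\X\beta(G)\bar F .$$
A union bound over the pairs of beads gives $1-Z_N\lesssim N^2R^3+N(R/\ell)^3\to0$. Hence $H(0)\le\beta(2)\le1$.

\medskip
\noindent\textbf{Step 1. The entropy inequality.}
Let $\vartheta:=-\frac1N\nabla\log\Gamma$, so that $\D=N\int|\vartheta|_M^2\,d\mu$. Almost everywhere on
$$\mathcal E:=\{X\in\X:\ e^{-K}<G<e^K\}$$
we have $F^N=\Gamma\bar F$, $\vartheta=\xi-\bar\xi$ and $V=\bar V+M\vartheta$. Outside $\mathcal E$, $\vartheta$ vanishes almost everywhere. Therefore
\begin{equation}\label{chain}
\dot H=\int_\X J\cdot\nabla\log\Gamma-\int_\X(\Gamma-1)\partial_t\bar F=-\D-N\int\vartheta\cdot\bar V\,d\mu-\int_\X(\Gamma-1)\partial_t\bar F .
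\end{equation}
To justify this, we first insert a smooth compactly supported cutoff $\chi(X/r)\ge0$ in $H$. Then $\chi(X/r)\log\Gamma\in L^2(0,T;\mathbb V)$, and the usual chain rule for variational solutions applies. The additional term vanishes as $r\to\infty$, because $J\in L^1$ and $\log\Gamma$ is bounded. Young's inequality and Proposition \ref{prop_static}(i) bound the localized dissipation uniformly in $r$. Hence $\D\in L^1(0,T)$, and we may let $r\to\infty$.

The field $v$ is not tangent to $\partial\X$. We therefore introduce
$$\zeta:=\min\big(1,\ (d_{\min}/(10R)-1)_+\big),$$
which vanishes if $d_{\min}\le10R$ and equals $1$ if $d_{\min}\ge20R$. By \eqref{liouville},
$$
-\partial_t\bar F=\div(\zeta\bar Fv)-\bar F\,\mathcal R,\qquad\mathcal R:=v\cdot\nabla\zeta+(1-\zeta)\,\partial_t\log\bar F .
$$
We can now integrate by parts without boundary term:
$$\int_\X(\Gamma-1)\div(\zeta\bar Fv)=N\int\vartheta\cdot\zeta v\,d\mu.$$
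Inserting this into \eqref{chain} and using Young's inequality, we obtain
\begin{equation}\label{entropy}
\dot H+\frac12\D\le\int\Big(\frac N2|\bar V-\zeta v|_*^2+|\mathcal R|\Big)d\mu+\int_\X|\mathcal R|\,\bar F .
\end{equation}

\medskip
\noindent\textbf{Step 2. Estimate of the right-hand side.}
We split the first integral in \eqref{entropy} into three parts.
\begin{itemize}
\item On $\X\setminus\G$, the integrand is $O(N\sum_am_a^2)$ by Proposition \ref{prop_static}(i), \eqref{bounds} and $R^{-1}\lesssim N$. By \eqref{atypical}, the contribution is $O(1)$.
\item On $\Gs$ we have $\zeta=1$ and $\mathcal R=0$ almost everywhere. By Proposition \ref{prop_static}(ii) and (iii), the contribution is at most $CH+C\delta(\D+K)$.
\item On $\Gc$ we have $|v\cdot\nabla\zeta|\lesssim R^{-1}\max_a|v_a|\lesssim\ell\sqrt K/R$. The other terms are $O(NL^2)$ by Proposition \ref{prop_static}(i), \eqref{bounds} and \eqref{typical}. By \eqref{scales}, the integrand is $O(N\delta^{-3/2})$. By \eqref{close}, the contribution is at most $C\delta^{3/2}L^2(\D+K)\le C\delta(\D+K)$.
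\end{itemize}
The same bounds on $\mathcal R$, used with the admissible function $1$, show that the last integral in \eqref{entropy} is $O(\delta K)$. Altogether,
$$\dot H+\frac12\D\le CH+C\delta(\D+K).$$
For $N$ large we have $C\delta\le1/4$, and Gronwall's lemma gives
\begin{equation}\label{final}
\sup_{t\le T}H(t)+\int_0^T\D\,dt\lesssim\delta K .
\end{equation}

\medskip
\noindent\textbf{Step 3. Conclusion.}
If $s\ge e^K$, then $\beta(s)\ge(K-1)s$. Moreover $\mathbb P_t(G\le e^{-K})\le e^{-K}$. Hence \eqref{final} yields
\begin{equation}\label{goodmass}
\mathbb P_t(\X\setminus\mathcal E)\le\frac{H(t)}{K-1}+e^{-K}\lesssim\delta .
\end{equation}
Let $F'$ be the density $F^N$ conditioned on $\mathcal E$. It is symmetric, it is $O(\delta)$-close to $F^N$ in $L^1$, and $F'\le2e^K\bar F$. Its relative entropy with respect to $\bar F$ is thus at most $K+1$. By superadditivity, the relative entropy of its $k$-th marginal with respect to $f^{\otimes k}$ is at most $2k(K+1)/N$. Pinsker's inequality and $N^{-1/4}\lesssim\delta$ give \eqref{res1}.

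Under $\bar{\mathbb P}$, the variables $\psi(x_i,q_i)$ are independent with uniformly exponential tails. By Bernstein's inequality, the event in \eqref{res2} has $\bar{\mathbb P}$-probability at most $e^{-2K}$ if $C$ is large. By \eqref{goodmass}, its $\mathbb P_t$-probability is at most $C\delta+e^{-K}$. This proves \eqref{res2}.

Finally, on $\mathcal E$ we have $\mathbb P_t=\mu$ and $\|u^N-\bar u\|=|\vartheta|_M$. By Proposition \ref{prop_static}(ii), \eqref{near} and the Sobolev inequality,
$$
\|u^N-u\|_{L^2+L^6}^2\lesssim|\vartheta|_M^2+\frac{\mathcal W}N+\lambda RL^2\quad\text{on }\mathcal E\cap\Gs .
$$
By Proposition \ref{prop_static}(iii) and \eqref{final}, the integral of the right-hand side with respect to $d\mu\,dt$ is $O(\delta)$. By \eqref{goodmass}, \eqref{atypical}, \eqref{close} and \eqref{final}, the time integral of $1-\mathbb P_t(\mathcal E\cap\Gs)$ is also $O(\delta)$. This proves \eqref{res3}. \qed

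\subsection{Proof of Theorem \ref{thm2}}
We restore the index $\ell$. Since $NR\to\infty$, we have $\ell\to0$. For $N$ large, Proposition \ref{prop_pde} provides a smooth solution $(f_\ell,u_\ell)$ on $[0,T]$. By \eqref{ell_limit} and the Sobolev embedding, $\|u_\ell(t)\|_{W^{2,\infty}}\le\Lambda$ with $\Lambda$ independent of $N$. Theorem \ref{thm1} therefore applies. We combine it with \eqref{ell_limit}, using $\|f_\ell^{\otimes k}-f^{\otimes k}\|_{L^1}\le k\|f_\ell-f\|_{L^1}$ and $N^{-1/4}\lesssim\ell\simeq(NR)^{-1/2}$. \qed

\subsection{Proof of Corollary \ref{cor}}
The map $r\mapsto q$ is an isometry onto $\mathcal C$. Hence $\sigma=\frac1{2\tau}\int r\otimes r\,f\,dr$ and
$$\partial_tf+u\cdot\nabla_xf+(\nabla u\,r)\cdot\nabla_rf=\div_r\Big(\nabla_rf+\frac r{2\tau}f\Big).$$
Integrating against $1$ and $r\otimes r/(2\tau)$, we find $\partial_t\rho+u\cdot\nabla\rho=0$ and
$$\partial_t\sigma+u\cdot\nabla\sigma-\nabla u\,\sigma-\sigma\nabla u^\top=\frac1\tau(\rho\,\mathbb I-\sigma).$$
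This gives \eqref{oldroyd} for $S=\sigma-\rho\mathbb I$, once $\nabla\rho$ is absorbed into the pressure. The convergence of $\rho^N$ and $S^N$ is the second estimate of Theorem \ref{thm2}, applied to a bounded function of $x$ times a polynomial of degree at most two in $r$. \qed

\appendix
\section{Technical lemmas}
Let $\mathcal Y\subset\R^3$ be a finite set. We denote by $\mathcal Y_c$ the set of its points that lie at distance less than $20R$ from another point of $\mathcal Y$. Let $\bar y$ be the largest third coordinate of a point of $\mathcal Y_c$, with $\bar y=-\infty$ if $\mathcal Y_c$ is empty. We set
$$
\mathcal F:=\{y:\dist(y,\mathcal Y)>2R\},\quad\mathcal O:=\mathcal F\cap\{y_3\ge\bar y\},\quad\omega(y):=\min\Big(1,\frac{\dist(y,\mathcal Y)}R-2\Big).
$$
For a cube $Q$, we write $jQ$ for the concentric cube that is $j$ times larger.

\begin{lemma}\label{lem_hardy}
Let $Q$ be a cube of side $\lambda\ge100R$ parallel to the axes. For all $p\in\mathcal Y$, $r>0$ and $\psi\in H^1_{\rm loc}(\mathcal F)$ we have, with a universal constant,
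$$
\int_{Q\cap\mathcal O}\frac{1_{|y-p|\le r}}{|y-p|^2}\,\psi^2\,dy\lesssim\int_{5Q\cap\mathcal F}\omega|\nabla\psi|^2+\frac r{\lambda^3}\int_{5Q\cap\mathcal F}\psi^2 .
$$
\end{lemma}
\begin{proof}
We may assume that $Q$ meets $\mathcal O$. Let $I_1:=\int_{5Q\cap\mathcal F}\omega|\nabla\psi|^2$ and $I_0:=\int_{5Q\cap\mathcal F}\psi^2$. We construct $\psi_2\in H^1(Q)$ such that
\begin{equation}\label{approx_ext}
\int_Q|\nabla\psi_2|^2+\frac1{R^2}\int_{Q\cap\mathcal O}|\psi-\psi_2|^2\lesssim I_1,\qquad\int_Q\psi_2^2\lesssim I_0 .
\end{equation}
We use twice the following one-dimensional inequality, which results from an integration by parts:
\begin{equation}\label{hardy1d}
\int_0^s\phi(t)^2\,dt\le4\int_0^st^2\phi'(t)^2\,dt\qquad\text{if }\phi\in H^1_{\rm loc}((0,s])\text{ and }\phi(s)=0 .
\end{equation}

\smallskip
\noindent\textbf{Step 1. Isolated points.}
Let $p'\in\mathcal Y\setminus\mathcal Y_c$ be such that $B(p',3R)$ meets $4Q$. The balls $B(p',4R)$ are disjoint and contained in $5Q$, and $\omega=1$ on the annulus $A:=\{3R<|y-p'|<4R\}$. We extend $\psi|_A$ to $B(p',3R)$ by subtracting its mean, reflecting, truncating and adding the mean again. By Poincar\'e's inequality on $A$, this extension $\psi_1$ satisfies
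$$\int_{B(p',3R)}|\nabla\psi_1|^2\lesssim\int_A|\nabla\psi|^2,\qquad\int_{B(p',3R)}\psi_1^2\lesssim\int_A\psi^2.$$
On the shell $A':=\{2R<|y-p'|<3R\}$ we have $(|y-p'|-2R)^2\le R^2\omega$, and $\psi-\psi_1$ vanishes on the outer sphere. Applying \eqref{hardy1d} along rays, we get
$$\frac1{R^2}\int_{A'}|\psi-\psi_1|^2\lesssim\int_{A\cup A'}\omega|\nabla\psi|^2 .$$
Outside the balls $B(p',3R)$ we set $\psi_1=\psi$. Define $\mathcal F_c$ and $\omega_c$ like $\mathcal F$ and $\omega$, with $\mathcal Y_c$ in place of $\mathcal Y$. Then $\psi_1$ is defined on $4Q\cap\mathcal F_c$, and $\omega_c=\omega$ there outside these balls. Summing over $p'$, we obtain
$$
\int_{4Q\cap\mathcal F_c}\omega_c|\nabla\psi_1|^2+\frac1{R^2}\int_{4Q\cap\mathcal F}|\psi-\psi_1|^2\lesssim I_1,\qquad\int_{4Q\cap\mathcal F_c}\psi_1^2\lesssim I_0 .
$$

\smallskip
\noindent\textbf{Step 2. Clustered points.}
The half-space $\{y_3\ge\bar y+3R\}$ is contained in $\mathcal F_c$, and $\omega_c=1$ on it. If it contains $Q$, we take $\psi_2=\psi_1$. Otherwise, we let $\psi_2=\psi_1$ on this half-space and extend $\psi_2$ by even reflection. Since $Q$ meets $\{y_3\ge\bar y\}$, only values of $\psi_1$ in $4Q$ are used. The bounds on $\psi_2$ and $\nabla\psi_2$ in \eqref{approx_ext} follow.

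Consider a vertical line that meets $Q$. Above the height $\bar y$, the distance to each point of $\mathcal Y_c$ increases along the line. The line therefore meets $\mathcal F_c\cap\{y_3\ge\bar y\}$ in a half-line, which starts at a height $s_0\in[\bar y,\bar y+2R]$. On this half-line,
$$\dist(y,\mathcal Y_c)^2\ge4R^2+(y_3-s_0)^2.$$
Hence $(y_3-s_0)^2\lesssim R^2\omega_c$ for $s_0<y_3<\bar y+3R$. We apply \eqref{hardy1d} to $\psi_1-\psi_2$ on this segment and integrate over the lines. This gives $R^{-2}\int_{Q\cap\mathcal O}|\psi_1-\psi_2|^2\lesssim I_1$, and \eqref{approx_ext} is proved.

\smallskip
\noindent\textbf{Step 3. Conclusion.}
Let $\bar\psi$ be the mean of $\psi_2$ on $Q$. Since $|y-p|>2R$ on $\mathcal O$, the left-hand side in the statement is at most a constant times
$$
\frac1{R^2}\int_{Q\cap\mathcal O}|\psi-\psi_2|^2+\int_Q\frac{|\psi_2-\bar\psi|^2}{|y-p|^2}\,dy+r\,\bar\psi^2 .
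$$
We extend $\psi_2-\bar\psi$ to a function in $H^1(\R^3)$ with comparable Dirichlet energy. Hardy's inequality on $\R^3$ then bounds the second term by $C\int_Q|\nabla\psi_2|^2$. As $\bar\psi^2\le\lambda^{-3}\int_Q\psi_2^2$, the result follows from \eqref{approx_ext}.
\end{proof}

The last statement is Adamczak's version of Talagrand's inequality \cite[Theorem 4]{Adamczak}, specialized to a Hilbert space. We recall that $\|Z\|_{\psi_1}:=\inf\{t>0:\mathbb Ee^{|Z|/t}\le2\}$.

\begin{theorem}[Adamczak]\label{thm_ada}
Let $Y_1,\dots,Y_N$ be independent centred random variables in a separable Hilbert space. Set
$$Z:=\Big\|\sum_iY_i\Big\|,\qquad\varsigma^2:=\sup_{\|w\|\le1}\sum_i\mathbb E\langle Y_i,w\rangle^2,\qquad\kappa:=\big\|\max_i\|Y_i\|\big\|_{\psi_1},$$
and assume $\kappa<\infty$. There is a universal constant $C$ such that, for all $s\ge0$,
$$
\mathbb P(Z\ge2\,\mathbb EZ+s)\le\exp\Big(-\frac{s^2}{4\varsigma^2}\Big)+3\exp\Big(-\frac s{C\kappa}\Big).
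$$
\end{theorem}

\end{document}
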